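\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\gs}{g_{\mathrm{sc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{\bf The lower tail of the largest eigenvalue of Wigner matrices:\\
universal moderate deviations and exact large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the probability that the largest eigenvalue of an $N\times N$ Wigner matrix lies below the spectral edge. For symmetric entries that are bounded or uniformly log-concave, including random signs, the Tracy--Widom tail exponent $\beta x^3/24$ is shown to hold in the whole moderate deviation range $1\ll x\ll N^{2/3}$. For symmetric log-concave entries we prove the large deviation limit at speed $N^2$ and find the rate function explicitly. It depends on the off-diagonal law through the Cram\'er transform of its square.
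\end{abstract}

\section{Introduction}

In \cite{BDMMZ}, Baik, Deift, McLaughlin, Miller and Zhou determined the lower tail of the passage time in Johansson's percolation model \cite{Jo}. Let $\chi_N$ be the passage time, normalized so that it converges to the GUE Tracy--Widom law. Their estimate is
\begin{equation}\label{e-source}
\log\Prob(\chi_N\le -x)=-\tfrac1{12}x^3+O(x^4N^{-2/3})+O(\log x),\qquad L\le x\le\delta_0N^{2/3}.
\end{equation}
At one end of the range this matches the tail of the limit law. At the other it matches the large deviation rate at speed $N^2$ found in \cite{Jo}. Both results rest on exact formulae. Since the Tracy--Widom law is universal, two questions arise. Does the cubic law hold over the same range when there is no exact formula? And what replaces it at the large deviation scale? We treat both questions for Wigner matrices, the basic non-solvable model with Tracy--Widom fluctuations.

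Let $\xi$ and $d$ be real random variables, with $\xi$ symmetric and $\E\xi^2=1$. Let $\xi_{ij},\xi'_{ij}$ and $d_i$ be independent copies of them. For $\beta\in\{1,2\}$, let $H$ be the $N\times N$ Hermitian matrix with $h_{ii}=d_i/\sqrt N$ and, for $i<j$,
\[
h_{ij}=\frac{\xi_{ij}}{\sqrt N}\quad(\beta=1),\qquad
h_{ij}=\frac{\xi_{ij}+\mathrm i\xi'_{ij}}{\sqrt{2N}}\quad(\beta=2).
\]
Gaussian $\xi$ and $d\sim\mathcal N(0,2/\beta)$ give the GOE and the GUE, which we denote by $H_G$. For symmetric sub-Gaussian entries, Soshnikov \cite{So} proved that $N^{2/3}(\lm-2)$ converges to the Tracy--Widom law $F_\beta$. This law satisfies $\log F_\beta(-x)\sim-\beta x^3/24$ as $x\to\infty$.

For $H_G$ the lower tail is well understood. Bounds of the form $e^{-cx^3}$ are proved in \cite{LR}, and the constant $\beta/24$ is obtained in a moderate range in \cite{BBBK}. The large deviation rate follows from \cite{BG} and was evaluated in \cite{DM}.

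For general entries most results concern the upper tail; see \cite{FS} for small deviations and \cite{GH,CDG} for large deviations at speed $N$. The lower tail is a collective event, in which about $x^{3/2}$ eigenvalues must move. Rigidity \cite{EYY} and concentration \cite{GZ} give upper bounds that are not sharp. Erd\H os and Xu \cite{EX} obtained cubic bounds for $x$ up to order $(\log N)^{1/3}$. Large deviations at speed $N^2$ for non-Gaussian entries are a well-known open problem (see \cite{Gu}); the result of \cite{BC} concerns heavier tails and a lower speed. To our knowledge the lower tail rate function was not known for any non-Gaussian $\xi$.

Call a law \emph{admissible} if it is symmetric and either has bounded support or has a density $e^{-U}$ with $U(t)-\kappa t^2$ convex for some $\kappa>0$. Our first result is the universal form of \eqref{e-source}.

\begin{thm}\label{thm1}
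Let $\xi$ and $d$ be admissible. There are constants $L,\delta_0,c>0$ such that, uniformly for $L\le x\le\delta_0N^{2/3}$,
\[
\log\Prob\bigl(\lm\le2-xN^{-2/3}\bigr)=-\frac{\beta}{24}x^3\Bigl(1+O(x^{-1/2})+O\bigl((xN^{-2/3})^{c}\bigr)\Bigr).
\]
\end{thm}

The choice $x=yN^{2/3-\alpha}$ gives the first corollary below. The second follows by monotonicity in $\delta$.

\begin{cor}[Moderate deviations]
For admissible entries, $0<\alpha<\frac23$ and $y>0$,
\[
\lim_{N\to\infty}\frac{\log\Prob(\lm\le2-yN^{-\alpha})}{y^3N^{2-3\alpha}}=-\frac\beta{24}.
\]
\end{cor}

\begin{cor}[Small deviation inequality]
For admissible entries there are $C,c>0$ such that $\Prob(\lm\le2-\delta)\le Ce^{-cN^2\delta^3}$ for all $N$ and all $0<\delta\le2$.
\end{cor}

At a fixed distance from the edge the law of the entries matters. Set
\[
\Lambda^*(s)=\sup_{r\ge0}\bigl\{-rs-\log\E e^{-r\xi^2}\bigr\},\qquad s>0.
\]
Let $J(y)=\infty$ for $y\le0$, $J(y)=\frac14-\log y$ for $0<y\le1$, and $J(y)=0$ for $y\ge2$. On $[1,2]$ define $J$ parametrically by
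\begin{equation}\label{e-J}
y=\frac{2(1-\gamma)}{\sqrt{1+2\gamma-4\gamma^2}},\qquad
J(y)=\tfrac12\log(1+2\gamma-4\gamma^2)+3\gamma^2-\gamma,\qquad 0\le\gamma\le\tfrac12 .
\end{equation}
There $yJ'(y)=-8\gamma^2(1-\gamma)$, so $J$ is nonincreasing and $C^1$ on $(0,\infty)$.

\begin{thm}\label{thm2}
Let $\xi$ have an even log-concave density. Suppose that $t^{-2}\log\Prob(d\le-t)\to-1/(2v)$ as $t\to\infty$, for some $v\in[0,\infty)$. Then for every $y\in\R$, $\lim_{N\to\infty}N^{-2}\log\Prob(\lm\le y)=-I(y)$, where
\begin{equation}\label{e-I}
I(y)=\inf_{0<s\le1,\ m\ge0}\Bigl\{\frac\beta2\Lambda^*(s)+\frac{m^2}{2v}+\frac\beta2J\Bigl(\frac{y+m}{\sqrt s}\Bigr)\Bigr\}.
\end{equation}
When $v=0$, for instance when $d$ is bounded, the variable $m$ is fixed at $0$.
\end{thm}

The three terms are the costs of lowering the variance of the entries to $s$, of shifting the diagonal by $-m$, and of deforming the spectrum at fixed mean and variance. The last cost does not depend on the law of the entries.

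\begin{rem}
For $H_G$, formula \eqref{e-I} gives $I(0)=\frac\beta4\log3$, in agreement with \cite{DM}. In general, as $\delta\downarrow0$,
\[
I(2-\delta)=\frac{\beta}{24}\delta^3+\frac{\beta}{256}\bigl(11-4\Var(\xi^2)-2\beta v\bigr)\delta^4+O(\delta^5).
\]
So universality fails at the next order, and the range $x\ll N^{2/3}$ for the cubic law is the largest possible.
\end{rem}

\begin{rem}
The error exponents in Theorem \ref{thm1} are not optimized, and symmetry of the entries is used in both proofs. For random signs and fixed small $\delta$ we determine the rate only up to a factor $1+O(\delta^c)$. We do not prove that the limit exists in that case.
\end{rem}

Both proofs use the tilted measure proportional to $e^{-N\tr f(H)}d\Prob$, where $f$ is a soft wall. This measure lives on events of probability as small as $e^{-cN^2}$, about which the usual local laws say nothing.

For Theorem \ref{thm1} we condition on a minor. The remaining row is then close to a quadratic spin system at high temperature, which we control with the decomposition of Bauerschmidt and Bodineau \cite{BB}. This gives a local law under the tilted measure, and a Green function comparison as in \cite{EYY} becomes possible. Outliers are excluded by means of a barrier similar to that of \cite{BSS}.

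For Theorem \ref{thm2} we remove two rows. We show that the rest of the matrix acts on a single entry only through a Gaussian factor. This gives a Hamilton--Jacobi equation for the free energy, as in mean-field models \cite{Mo}. A related equivalence between Ising and spherical matrix models was proposed in the physics literature \cite{CKPR}.

Section \ref{sec-basic} introduces the soft wall and states the main estimate for it, Proposition \ref{prop-main}. Section \ref{sec-row} describes the law of a row, Section \ref{sec-prop} proves the proposition, and Section \ref{sec-pf1} deduces Theorem \ref{thm1}. Sections \ref{sec-entry} and \ref{sec-pf2} prove Theorem \ref{thm2}, independently of Theorem \ref{thm1}.

\section{Basic identities and the soft wall}\label{sec-basic}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Constants $C,c$ may depend on the laws of $\xi$ and $d$, and on fixed moment exponents. Let $G(z)=(z-H)^{-1}$ and $g=N^{-1}\tr G$. Let $\gs(z)$ be the root of $g^2-zg+1=0$ with $|\gs|\le1$.

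Fix an index $i$. Let $B$ be the minor of $H$ without row and column $i$, and put $R(z)=(z-B)^{-1}$ and $g_B=N^{-1}\tr R$. Let $u/\sqrt N$ be the off-diagonal part of column $i$. We call $(u,d_i)$ the \emph{row}. Schur's formula gives
\begin{gather}
\frac1{G_{ii}}=S:=z-g_B-\Delta,\qquad \Delta:=\frac{d_i}{\sqrt N}+\frac{u^*Ru}{N}-g_B,\label{e-schur}\\
\sqrt N\,G_{ij}=G_{ii}(u^*R)_j,\qquad g-g_B=\frac{S'}{NS}.\label{e-schur2}
\end{gather}
We also have
\begin{equation}\label{e-ward}
|S'|\le\frac{\im S}{\im z},\quad |g-g_B|\le\frac1{N|\im z|},\quad
|Re_j|^2=\frac{|\im R_{jj}|}{|\im z|},\quad \|R\|_2^2=\frac{N|\im g_B|}{|\im z|}.
\end{equation}

Up to the end of Section \ref{sec-pf1}, the entries are admissible, $\delta$ is small, and
\begin{equation}\label{e-par}
N^{-1}\le\delta^{3/2},\quad K=\delta^{-1/10000},\quad\eta=\delta/K,\quad\sigma=K^{14}\delta^{1/2},\quad\vartheta=\delta^{0.09}.
\end{equation}
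The symbol $o(\cdot)$ refers to $\delta\to0$, uniformly in $N$. An event has \emph{high probability} if, for each fixed $D$, it fails with probability $O(\delta^D)$.

Fix $w\in[2-2\delta,2-\delta/2]$. Define $f$ by $f(-\infty)=0$ and
\[
f'(\lambda)=\frac{\sigma}{1+e^{-(\lambda-w)/\eta}}-\frac{\sigma}{1+e^{-(\lambda-w-\sigma^2)/\eta}} .
\]
Then $f$ increases from $0$ to $\sigma^3$. Since $(\log f')'\le1/\eta$, we have
\begin{equation}\label{e-f}
f'\le\min(\sigma,f/\eta),\qquad f(\lambda)\le\sigma\eta\, e^{(\lambda-w)/\eta},\qquad f'\ge\sigma/3\ \text{ on }[w,w+\sigma^2].
\end{equation}
Set
\[
Z_H=\E e^{-N\tr f(H)},\qquad d\nu=Z_H^{-1}e^{-N\tr f(H)}d\Prob .
\]

\begin{prop}\label{prop-main}
For all sufficiently small $\delta$ the following hold.
\begin{itemize}
\item[(a)] $|\log Z_H-\log Z_{H_G}|\le N^2\delta^{3.03}$.
\item[(b)] If $Z_H\ge e^{-KN^2\delta^3/2}$, then $\nu(\lm\le w+2\eta)\ge\frac12$.
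\end{itemize}
\end{prop}

Let $\Gamma$ consist of the lines $\im z=\pm\eta$, oriented counterclockwise around $\R$. Put
\[
\langle\varphi\rangle=\frac1{2\pi\mathrm i}\int_\Gamma f'(z)\varphi(z)\,dz,\qquad \omega(dz)=\sigma^{-3}|f'(z)|\,|dz| .
\]
Then $\langle1\rangle=0$, $\langle(z-\lambda)^{-1}\rangle=f'(\lambda)$ and $-\langle\log(z-\lambda)\rangle=f(\lambda)$, with the principal logarithm. On $\Gamma$ we have $|f'(z)|\le Cf'(\re z)$. Hence, for fixed $q\ge0$,
\begin{equation}\label{e-omega}
|\langle\varphi\rangle|\le\sigma^3\!\int|\varphi|\,d\omega,\qquad\int|z-2|^q\,d\omega\le C\sigma^{2q},\qquad|\gs(z)-1|\le C|z-2|^{1/2}.
\end{equation}
Since $S=\det(z-H)/\det(z-B)$ and the eigenvalues interlace,
\begin{equation}\label{e-rowpot}
\tr f(H)-\tr f(B)=-\langle\log S\rangle\in[0,\sigma^3].
\end{equation}

\section{The law of a row}\label{sec-row}

In this section any subset of the variables $\xi_{ij},\xi'_{ij},d_i$ may be replaced by their counterparts in $H_G$. The estimates are uniform in the subset.

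\begin{lem}\label{lem-quad}
There is $a_0>0$ with the following property. Let $A$ be Hermitian (real if $\beta=1$) with $\|A\|\le a\le a_0$, and tilt the product law of $u$ by $e^{-u^*Au}$. Then, for every vector $\psi$ and matrix $M$:
\begin{itemize}
\item[(i)] $\Prob(|\psi^*u|>t|\psi|)\le Ce^{-ct^2}$.
\item[(ii)] $|\E u^*Mu-\tr M|\le C\|M\|_2\|A\|_2$, and
\[
\Prob(|u^*Mu-\E u^*Mu|>t)\le C\exp\bigl(-c\min(t^2/\|M\|_2^2,\ t/\|M\|)\bigr).
\]
\item[(iii)] If $M\ge0$, then $\E u^*Mu\le\tr M-\frac2\beta\tr MA+C(a^2+\max_k|A_{kk}|)\tr M$.
\end{itemize}
\end{lem}

\begin{proof}
By separating real and imaginary parts we may assume that $\beta=1$ and that $\psi$ and $M=M^T$ are real. Put $T=2(a-A)$, so that $0\le T\le4a$. Following \cite{BB}, let $X$ be the sum of $T^{1/2}u$ and an independent standard Gaussian vector, and let $\phi=T^{1/2}X$.

Given $X$, the coordinates $u_k$ are independent, with their original laws tilted by $e^{\phi_ku_k-au_k^2}$. By admissibility, these tilted laws have centered moments bounded uniformly in $\phi_k$. Let $L_k(\phi_k)$ be the logarithm of the normalizing constant. Its derivatives of order two and higher are bounded. The density of $X$ is proportional to $\exp(-|X|^2/2+\sum L_k(\phi_k))$. By \cite{BL}, $X$ satisfies a Poincar\'e inequality with constant $1+Ca$.

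Let $m=(L_k'(\phi_k))_k$ and $Q=\mathrm{diag}(L_k''(\phi_k))$. Conditioning on $X$ gives
\begin{equation}\label{e-var}
\Var(\psi^Tu)\le\E\psi^TQ\psi+(1+Ca)\E|T^{1/2}Q\psi|^2\le C|\psi|^2 .
\end{equation}
The same bound holds after any further linear tilt of $u$. As $\E u=0$ by symmetry, (i) follows.

Given $X$, the form $u^TMu$ has variance at most $C(\|M\|_2^2+|Mm|^2)$. Its conditional mean is $m^TMm+\tr MQ$, whose squared gradient in $X$ obeys the same bound. Also $\E|Mm|^2\le\E|Mu|^2\le C\|M\|_2^2$. Thus $\Var(u^TMu)\le C\|M\|_2^2$ for all $A$ of small norm. Differentiating the mean along $sA$, $0\le s\le1$, gives the first part of (ii). Applying the variance bound to $A-sM$ gives
\[
\log\E e^{s(u^TMu-\E u^TMu)}\le Cs^2\|M\|_2^2\qquad\text{for }|s|\,\|M\|\le c,
\]
which gives the second part.

Let $\kappa_k$ be the fourth cumulant of the original law of $u_k$. By symmetry,
\[
L_k''(\phi_k)=1-a(\kappa_k+2)+\tfrac12\kappa_k\phi_k^2+O(a^2+\phi_k^4).
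\]
The definition of $X$ and (i) give $\E\phi_k^2=T_{kk}+O(a^2)$ and $\E\phi_k^8\le Ca^4$. Hence $\E Q_{kk}=1-2a-\kappa_kA_{kk}+O(a^2)$ and $\E|(Q-1)\psi|^2\le Ca^2|\psi|^2$. Now \eqref{e-var} gives $\Cov(u)\le1-2a+T+C(a^2+\max|A_{kk}|)$, which is (iii).
\end{proof}

Call a minor $B$ \emph{regular} if $|g_B-\gs|\le\vartheta$ and $\max_j|R_{jj}|\le2$ whenever $|\im z|\ge\eta$.

\begin{lem}\label{lem-weak}
With $\nu$-probability at least $1-e^{-N^{1/20}}$, all $N$ minors are regular, $\max|h_{ij}|\le\delta^{1/5}$, and $\max_{i,j}|G_{ij}-\gs1_{i=j}|\le\vartheta$ whenever $|\im z|\ge\eta$.
\end{lem}

\begin{proof}
Let $\theta=\delta^{1/5}$, and fix $z$ and $B$. Under $\Prob$, Lemma \ref{lem-quad} with $A=0$ and \eqref{e-ward} show that $|\Delta|\le\theta(1+|g_B|)$, except with probability $Ce^{-cN\eta\theta^2}$. The same is true of each bound $|h_{ij}|\le\theta$. By \eqref{e-rowpot}, the conditional law of the row under $\nu$ has density at most $e^{N\sigma^3}$. We have $\sigma^3=o(\eta\theta^2)$ and $N\eta\theta^2\ge N^{0.06}$. So under $\nu$ each of these bounds fails with probability at most $Ce^{-cN^{0.06}}$. A grid of polynomial size makes them uniform in $i$ and in $|z|\le N^2$. For $|z|>N^2$ the lemma is trivial.

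Thus $1/G_{ii}=z-g+O(\theta(1+|g|))$ for all $i$. Wherever $|g-\gs|\le\frac14$, averaging over $i$ gives $|g-\gs|\,|g-1/\gs|\le C\theta$. Decrease $\im z$ from $+\infty$. The distance between $\gs$ and $1/\gs$ decreases along the way, so continuity yields $|g-\gs|\le C\sqrt\theta$. Then also $|G_{ii}-\gs|\le C\sqrt\theta$.

Under $\nu$, a minor has density proportional to $e^{-N\tr f(B)}$ times a factor in $[e^{-N\sigma^3},1]$. The same argument therefore applies to it and shows that it is regular. For regular $B$, Lemma \ref{lem-quad}(i) gives $|(u^*R)_j|\le\theta\sqrt N$, except with $\Prob$-probability $Ce^{-cN\eta\theta^2}$. This passes to $\nu$ as before and bounds $G_{ij}$ through \eqref{e-schur2}.
\end{proof}

Let $\pi$ be the conditional law of the row given $B$, under $\nu$. The bound $e^{N\sigma^3}$ on its density is too weak for what follows. The next lemma shows that $\pi$ is a quadratic tilt up to a density close to $1$.

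\begin{lem}\label{lem-row}
Let $B$ be regular. There are a Hermitian matrix $A=f'(B)+A'$ and a real number $b$ such that
\begin{gather}
\|A\|\le\delta^{0.49},\qquad\max_j|A_{jj}|+|b|/\sqrt N\le\delta^{1.49},\qquad\|A'\|\le\delta^{0.55},\label{e-A1}\\
\|A'\|_2\le\delta^{1.55}\|R(2+\mathrm it)\|_2\qquad(0<t\le\sigma^2).\label{e-A2}
\end{gather}
Moreover, let $\pi_0$ be the product law of the row tilted by $e^{-u^*Au-bd_i}$. For each fixed $p$ and small $\delta$,
\begin{equation}\label{e-dens}
\|d\pi/d\pi_0-1\|_{L^p(\pi_0)}\le\delta^{0.55}.
\end{equation}
\end{lem}

\begin{proof}
Consider the functions $S_0(z)=z-m-\tr(MR(z))$, with $m\in\R$ and $M\ge0$, that satisfy $|S_0-(z-g_B)|\le\vartheta$ on $\Gamma$. They form a compact convex set of finite dimension. Each satisfies $|S_0|\ge\frac12$ and $|1/S_0-1|\le C(\vartheta+|z-2|^{1/2})$ on $\Gamma$. Given $S_0$, put
\[
A=\langle R/S_0\rangle,\qquad A'=\langle(1/S_0-1)R\rangle,\qquad b=\sqrt N\langle1/S_0\rangle .
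\]
By \eqref{e-omega}, the three quantities in \eqref{e-A1} are at most $C\sigma^3/\eta$, $C\sigma^3$ and $C\sigma^3\vartheta/\eta$. With $z_1=2+\mathrm it$ we have $R(z)=(1+(z_1-z)R(z))R(z_1)$, and so $\|A'\|_2\le C\sigma^5\vartheta\eta^{-1}\|R(z_1)\|_2$. By \eqref{e-par} this proves \eqref{e-A1} and \eqref{e-A2}.

Write $\E_0$ for expectation under $\pi_0$. Under $\pi_0$ the variable $d_i$ has mean $O(|b|)$ and is sub-Gaussian about its mean. So Lemma \ref{lem-quad}(ii) gives, for any $z$ outside the spectrum of $B$,
\begin{equation}\label{e-Delta}
|\E_0\Delta|\le C\Bigl(\delta^{1.49}+\frac{\|R\|_2\|A\|_2}N\Bigr),\qquad
\|\Delta-\E_0\Delta\|_{L^p(\pi_0)}\le C\Bigl(\frac1{\sqrt N}+\frac{\|R\|_2}N\Bigr).
\end{equation}
For $|\im z|\ge\eta$ we have $\|R\|_2^2\le2N/\eta$. Hence $\|A\|_2\le C\sigma^3\sqrt{N/\eta}$ and $|\E_0\Delta|\le C\delta^{0.49}$. Thus $S_0\mapsto\E_0S$ maps our convex set continuously into itself. By Brouwer's theorem we may choose $S_0=\E_0S$.

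By \eqref{e-rowpot}, $d\pi/d\pi_0$ is proportional to $e^X$, where
\[
X=N\bigl\langle\log S-\log S_0-\zeta/S_0\bigr\rangle,\qquad\zeta=S-S_0 .
\]
The values $S$ and $S_0$ lie in the same half-plane, and $|S|\ge\eta$. Therefore
\[
|X|\le CN\sigma^3\log(1/\eta)\int\min(|\zeta|^2,|\zeta|)\,d\omega .
\]
By the choice of $S_0$, $\zeta$ is centered under $\pi_0$. By Lemma \ref{lem-quad}(ii), $N\eta\min(|\zeta|^2,|\zeta|)$ has a bounded exponential moment. Since $\sigma^3\log(1/\eta)=o(\eta)$, Jensen's inequality gives $\E_0e^{2p|X|}\le C$. Also, by \eqref{e-Delta},
\[
\|X\|_{L^{2p}(\pi_0)}\le C\sigma^3\log(1/\eta)\int\Bigl(1+\frac{|\im g_B|}\eta\Bigr)d\omega\le\delta^{0.57}.
\]
The inequality $|e^X-1|\le|X|e^{|X|}$ now gives \eqref{e-dens}.
\end{proof}

By \eqref{e-dens} and H\"older's inequality, moment and tail bounds pass from $\pi_0$ to $\pi$. For example, if $|\im z|\ge\eta$, then $|G_{ii}|\le1/\eta$ always, and $|G_{ii}|\le2$ unless $|\Delta|>\frac14$. The latter event has probability at most $Ce^{-cN\eta}$. So for regular $B$,
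\begin{equation}\label{e-Gii}
\|G_{ii}(z)\|_{L^p(\pi)}\le C .
\end{equation}

\section{Proof of Proposition \ref{prop-main}}\label{sec-prop}

\subsection{The comparison}

We replace the real variables of $H$ by Gaussian ones, one at a time. Consider first an off-diagonal variable $t$ at position $(i,j)$. Write the matrix as $H^0+tE/\sqrt N$, and let $G^0$ be the resolvent of $H^0$. Call $H^0$ \emph{typical} if
\[
\max_{k,l\in\{i,j\}}|G^0_{kl}-\gs1_{k=l}|\le2\vartheta\ \text{ on }\Gamma,\qquad
\sqrt N\int(|G^0_{ij}|+|G^0_{ji}|)\,d\omega\le K\eta^{-1/2}.
\]
This has high probability under the tilted measures before and after the replacement. Indeed, for regular $B$, \eqref{e-schur2}, \eqref{e-Gii} and Lemma \ref{lem-quad}(i) give $\|\sqrt NG_{ij}\|_{L^p(\pi)}\le C\eta^{-1/2}$ and $\|t\|_{L^p(\pi)}\le C$ for every $p$. On the event of Lemma \ref{lem-weak}, the four entries of $G^0$ differ from those of $G$ by $O(|t|/\sqrt N)$. The claim follows from the inequalities of Minkowski and Markov.

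Fix a typical $H^0$, and put $\Psi(t)=N\tr f(H^0+tE/\sqrt N)-N\tr f(H^0)$. For $|t|\le c\sqrt N$,
\[
\Psi(t)=-N\Bigl\langle\log\Bigl(1-\frac{t\,p_1}{\sqrt N}+\frac{t^2p_2}N\Bigr)\Bigr\rangle,
\]
where $p_1=\tr G^0E$ and $p_2=-\beta^{-1}(G^0_{ii}G^0_{jj}-G^0_{ij}G^0_{ji})$. Thus $\Psi(t)=\sum_{k=1}^4c_kt^k+O(\sigma^3N^{-3/2}|t|^5)$. Using \eqref{e-omega} and $\langle1\rangle=0$, we find
\begin{align*}
|c_1|&=\sqrt N|\langle p_1\rangle|\le\delta^{0.99},&
|c_2|&=|\langle\tfrac12p_1^2-p_2\rangle|\le\delta^{1.58},\\
|c_3|&=\frac{|\langle\frac13p_1^3-p_1p_2\rangle|}{\sqrt N}\le\frac{\delta^{0.99}}N,&
|c_4|&=\frac{|\langle\frac14p_1^4-p_1^2p_2+\frac12p_2^2\rangle|}N\le\frac{\delta^{1.58}}N .
\end{align*}
In particular $|c_k|\le\delta^{0.76k}$. Interlacing gives $|\Psi|\le N\sigma^3$, so $|\Psi(t)|\le|t|+\delta t^2$ for all $t$. On $|t|\le c\sqrt N$, therefore, $e^{-\Psi(t)}$ equals a cubic polynomial up to an error $C\delta^{3.04}(1+t^{20})e^{|t|+\delta t^2}$. Larger values of $t$ contribute $O(e^{-cN})$ to expectations. The two laws of $t$ are sub-Gaussian and have the same first three moments. Hence the two values of $\E_te^{-\Psi(t)}$ have ratio $1+O(\delta^{3.04})$.

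Let $Z,Z'$ be the two partition functions, and let $\nu$ be the tilted measure belonging to $Z$. Then
\[
Z'\ge(1-C\delta^{3.04})\,\nu(H^0\text{ is typical})\,Z,
\]
and the same holds with the roles exchanged. So $|\log(Z'/Z)|\le C\delta^{3.04}$.

For a diagonal variable $t$, call $H^0$ typical if $|G^0_{ii}-\gs|\le2\vartheta$ on $\Gamma$. This has high probability by Lemma \ref{lem-weak}. For $|t|\le\vartheta\sqrt N$,
\[
\Psi(t)=-N\bigl\langle\log(1-tG^0_{ii}/\sqrt N)\bigr\rangle=c_1t+O(\delta^{1.58}t^2),\qquad|c_1|\le\sqrt N\delta^{1.58}.
\]
Larger $t$ contribute $O(e^{N\sigma^3-cN\vartheta^2})$. Both laws of $t$ are symmetric and sub-Gaussian, so for each of them
\[
|\log\E_te^{-\Psi(t)}|\le C(c_1^2+\delta^{1.58})\le CN\delta^{3.08}.
\]
There are at most $N^2$ off-diagonal steps and $N$ diagonal steps. This proves (a).

\subsection{The resolvent at the edge}

We turn to (b). Expectations without a subscript are now taken under $\nu$, which is invariant under permutations of the indices. We remove the row $i=1$. The hypothesis gives $\nu(\tr f(H)>KN\delta^3)\le e^{-K/2}$. So with high probability every minor satisfies
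\begin{equation}\label{e-energy}
\tr f(B)\le KN\delta^3,\qquad\text{and hence}\qquad\|f'(B)\|_2^2\le NK^{16}\delta^{5/2},
\end{equation}
by \eqref{e-rowpot} and \eqref{e-f}. Put $t_0=K^8\delta$.

\begin{lem}\label{lem-strong}
Let $t_0\le t\le\sigma^2$. With high probability, every minor satisfies
\begin{equation}\label{e-strong}
g_B(2+\mathrm it)=1-\sqrt{\mathrm it}\,\bigl(1+O(1/K)\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $z=2+\mathrm it$, $P=g^2-zg+1$ and $P_B=g_B^2-zg_B+1$. Put
\[
\Theta=K^6\delta,\qquad Y=\sqrt t+\sqrt{|P_B|},\qquad W=\Theta+\sqrt{\Theta|P_B|}.
\]
Then $Y/(Nt)\le\delta^{3/2}Y/t\le W\le CY^2$. From $(2g_B-z)^2=4P_B+z^2-4$ we get $|2g_B-z|+|\im g_B|\le CY$, and so $\|R\|_2^2\le CNY/t$.

Suppose that $B$ is regular and satisfies \eqref{e-energy}. Then $W\le C$. By \eqref{e-A2} and \eqref{e-Delta},
\[
|\E_0\Delta|\le C\bigl(\delta^{1.49}+K^8\delta^{5/4}\sqrt{Y/t}+\delta^{1.55}Y/t\bigr)\le CW,\qquad\|\Delta\|_{L^p(\pi_0)}\le C\sqrt W .
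\]
By \eqref{e-dens}, the bounds $CW$ and $C\sqrt W$ hold under $\pi$ as well. From \eqref{e-schur2}, \eqref{e-ward} and \eqref{e-Gii} we obtain $\|g-g_B\|_{L^p(\pi)}\le CY/(Nt)$. Since $P-P_B=(g-g_B)(g+g_B-z)$, this gives
\begin{equation}\label{e-PPB}
\|P-P_B\|_{L^p(\pi)}\le CY^2/(Nt)\le C\delta^{1/2}(\delta+|P_B|).
\end{equation}
Let $T=1-zG_{11}+gG_{11}=G_{11}(g-g_B-\Delta)$. Substituting $G_{11}=(1+G_{11}\Delta)/(z-g_B)$, we see that $|\E_\pi T|\le CW$ and $\|T\|_{L^p(\pi)}\le C\sqrt W$.

The average of $T$ over the $N$ choices of the removed row is $P$. Hence, for a fixed integer $q\ge1$, symmetry and \eqref{e-PPB} give
\[
\E|P|^{2q}=\E\bigl[TP^{q-1}\overline P^q\bigr]\le C\,\E\bigl[W(\Theta+|P_B|)^{2q-1}\bigr]+O(\delta^{2q}).
\]
The last term accounts for the exceptional minors, for which $|T|+|P|\le C\eta^{-2}$. By \eqref{e-ward} we always have $|P-P_B|\le CW$, so $\Theta+|P_B|\le C(\Theta+|P|)$. Therefore $\E|P|^{2q}\le C\Theta^{1/2}\E(\Theta+|P|)^{2q-1/2}$, which implies $\|P\|_{L^{2q}}\le C\Theta$. It follows that $|P|\le K\Theta\le t/K$ with high probability.

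By Lemma \ref{lem-weak} we may assume $|g|\ge\frac12$. Then $g+1/g=z+P/g$ lies in the upper half-plane, while $\im g<0$. So $g=\gs(z+P/g)=1-\sqrt{\mathrm it}\,(1+O(1/K))$. Finally $|g-g_B|\le1/(Nt)\le\sqrt t/K$ for every minor.
\end{proof}

\subsection{The outliers}

Call $B$ \emph{good} if it is regular and satisfies \eqref{e-energy}, as well as \eqref{e-strong} at $t=t_0$ and $t=\sigma^2/4$. With high probability all minors are good.

Let $\tau=K^{15}\delta^{-1/2}$. For a Hermitian matrix $M$, define $s(M)>\lm(M)$ by
\[
\tr(s(M)-M)^{-2}=N\tau .
\]
By interlacing, $s(B)\le s(H)$. Let $\chi$ vanish below $w+\eta$, equal $1$ above $w+2\eta$, and be linear in between. It suffices to show that $\E\chi(s(H))=o(1)$.

Fix a good $B$, and put $s=\max(s(B),w+\eta)$. From now on $R$, $S$ and $\Delta$ are evaluated at $s$. We have $\tr R^2\le N\tau$, with equality if $\chi(s)>0$.

\medskip\noindent\emph{Step 1: the size of $S$.}
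We claim that
\begin{equation}\label{e-gs}
g_B(s)\le1+o(\sigma),\qquad\text{and}\qquad g_B(s)\le1-\sigma/6\quad\text{if }s\ge w+\sigma^2 .
\end{equation}
At most $CNt_0^{3/2}$ eigenvalues of $B$ exceed $2-t_0$. For those within $t_0$ of $2$ this follows from \eqref{e-strong}, and for the others from \eqref{e-energy}. By Cauchy--Schwarz they contribute at most $C(\tau t_0^{3/2})^{1/2}=C\sigma/\sqrt K$ to $g_B(s)$. They contribute $O(\sqrt{t_0})=o(\sigma)$ to $g_B(2+\mathrm it)$ for $t\ge t_0$.

For the other eigenvalues put $e=2-\lambda\ge t_0$. Then
\[
\frac1{s-\lambda}\le\frac{e+3t_0}{e^2+t_0^2},\qquad\text{and}\qquad
\frac1{s-\lambda}\le\frac{e+t/2}{e^2+t^2}\quad\text{if }s\ge2+2t .
\]
The right sides are combinations of the real and imaginary parts of $(e+\mathrm it_0)^{-1}$ and of $(e+\mathrm it)^{-1}$. Sum them, with $t=\sigma^2/4$, and use \eqref{e-strong}. This gives \eqref{e-gs}.

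By \eqref{e-A2}, \eqref{e-energy} and \eqref{e-strong}, $\|A\|_2\le2K^8\delta^{5/4}\sqrt N$. Also $\sqrt{\tau/N}\le K^{8}\delta^{1/2}$. So \eqref{e-Delta}, \eqref{e-gs} and Lemma \ref{lem-quad}(ii) give
\begin{equation}\label{e-Ss}
\|\Delta\|_{L^p(\pi)}=o(\sigma),\qquad\pi(S<\tfrac12)\le Ce^{-c\sqrt{N/\tau}}\le e^{-N^{1/4}}.
\end{equation}

\medskip\noindent\emph{Step 2: a contraction.}
Let
\[
\Xi=1_{\{S\ge1/2\}}\frac{S'}{\tau S^2},\qquad S'=1+\frac{u^*R^2u}N .
\]
By Lemma \ref{lem-quad}(i), $\|u^*Mu\|_{L^p(\pi)}\le C\tr M$ for $M\ge0$. In particular $\|\Xi\|_{L^p(\pi)}\le C$. If $\chi(s)>0$, then Lemma \ref{lem-quad}(iii), \eqref{e-A1}, \eqref{e-dens} and \eqref{e-Ss} give
\[
\E_\pi\Xi\le\frac1{(s-g_B(s))^2}\Bigl(1-\frac2\beta\,\frac{\tr R^2f'(B)}{N\tau}\Bigr)+o(\sigma).
\]
By \eqref{e-strong}, the eigenvalues below $w$ contribute to $\tr R^2$ at most
\[
C(t_0/\eta)^2\|R(2+\mathrm it_0)\|_2^2\le CNt_0^{3/2}\eta^{-2}=CN\tau/K .
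\]
So if $s\le w+\sigma^2$, then $\tr R^2f'(B)\ge\sigma N\tau/4$ by \eqref{e-f}. If $s>w+\sigma^2$, we use the second bound in \eqref{e-gs} instead. In both cases
\begin{equation}\label{e-contr}
\E_\pi\Xi\le1-c\sigma\qquad\text{whenever }\chi(s)>0 .
\end{equation}

\medskip\noindent\emph{Step 3: the motion of the barrier.}
Suppose that $S\ge\frac12$, so that $s>\lm(H)$. Define $r$ by
\[
r\tr R^3=4u^*R^3u/N+4(S')^2 .
\]
For $z\ge s$, differentiating the last identity in \eqref{e-schur2} and using monotonicity in $z$ gives
\[
\tr(z-H)^{-2}=\tr R(z)^2-(\log S)''(z)\le\tr R(z)^2+r\tr R^3 .
\]
If $r\|R\|\le\frac13$, then $\tr R(s+r)^2\le\tr R^2-r\tr R^3$, and therefore $s(H)\le s+r$. In all cases, then,
\[
\chi(s(H))\le\chi(s)+r\bigl(\eta^{-1}+3\|R\|\bigr).
\]
We have $(\tr R^2)^2\le\tr R\,\tr R^3\le2N\tr R^3$. Also $\tr R^3\ge cN$, by H\"older's inequality if $s=s(B)$ and by regularity if $s=w+\eta$. Hence $\|r\|_{L^p(\pi)}\le C/N$. As $\|R\|\le\sqrt{N\tau}$, the last term in the display is $o(\sigma)$ in $L^2(\pi)$.

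\medskip\noindent\emph{Step 4: conclusion.}
Let $\Omega$ be the event that all minors are good. By symmetry and the definition of $s(H)$,
\[
\E\bigl[\chi(s(H));\Omega\bigr]=\E\Bigl[\chi(s(H))\,\frac{((s(H)-H)^{-2})_{11}}\tau;\ \Omega\Bigr].
\]
The fraction never exceeds $N$. If $S\ge\frac12$ and $\chi(s(H))>0$, then $s(H)\ge s$, so the fraction is at most $((s-H)^{-2})_{11}/\tau=\Xi$. Combining \eqref{e-Ss}, \eqref{e-contr} and Step 3, we obtain
\[
\E\chi(s(H))\le(1-c\sigma)\,\E\chi(s(B))+o(\sigma)\le(1-c\sigma)\,\E\chi(s(H))+o(\sigma).
\]
Thus $\E\chi(s(H))=o(1)$. This proves (b). \qed

\section{Proof of Theorem \ref{thm1}}\label{sec-pf1}

We need the Gaussian case in the whole range, so we include a proof. The lower bound follows the tridiagonal method of \cite{RRV,LR}. Throughout, $\delta=xN^{-2/3}$.

\begin{lem}\label{lem-gauss}
For $L\le x\le\delta_0N^{2/3}$,
\[
\log\Prob(\lm(H_G)\le2-\delta)=-\tfrac\beta{24}x^3\bigl(1+O(x^{-1/2}+\delta)\bigr).
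\]
\end{lem}

\begin{proof}
The eigenvalues have density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta e^{-\beta N\sum\lambda_i^2/4}$. Condition on $\lm\le y$, and let $Q=-N^{-1}\E\sum\lambda_i$ under this conditioning. Translating all eigenvalues shows that $\frac{d}{dy}\log\Prob(\lm\le y)=\frac\beta2N^2Q$. For real $z>y$, integrate by parts along the vector field $(\lambda_i-y)/(z-\lambda_i)$, which vanishes at the wall. This gives
\[
\frac Q{z-y}=\E\Bigl[g^2-zg+1-\Bigl(\frac2\beta-1\Bigr)\frac{g'}N\Bigr]\ge1-\frac{z^2}4,
\]
since $g'<0$. With $y=2-e$ and $z=2-e/2$ we get $Q\ge\frac14e^2(1-e/8)$. Integration over $0\le e\le\delta$ proves the upper bound.

By \cite{DE}, the eigenvalues are those of a tridiagonal matrix with independent entries $a_k\sim\mathcal N(0,2/(\beta N))$ and $b_k\sim\chi_{\beta(N-k)}/\sqrt{\beta N}$. Its quadratic form is
\[\sum_kq_k\psi_k^2-\sum_kb_k(\psi_{k+1}-\psi_k)^2,\qquad q_k=a_k+b_{k-1}+b_k .
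\]
Put $\delta'=\delta(1+x^{-1/2}+\delta)$ and $\delta_k=(\delta'-k/N)_+$. Let $\Prob'$ be the law of $(a_k-\delta_k/2,\ (1-\delta_k/4)b_k)_k$. Its entropy relative to $\Prob$ is at most
\[
(1+C\delta)\sum_k\frac{\beta N\delta_k^2}{8}\le(1+C\delta)\frac{\beta N^2\delta'^3}{24}.
\]
Moreover $\E'q_k\le2-\max(\delta',k/N)+\delta^2+C/N$. Outside an event of probability $Ce^{-cN}$, we have $b_k\ge\frac12$ for $k\le0.6N$ and $q_k\le\frac32$ for $k\ge N/2$.

Cover $[1,N/2]$ by consecutive blocks of length $\ell=\lceil N^{1/3}\rceil$. Let $M_j$ be the largest absolute value of a sum of $q_k-\E'q_k$ over a subinterval of block $j$. Summation by parts gives, within that block,
\[
\sum(q_k-\E'q_k)\psi_k^2\le\Bigl(\frac{M_j}\ell+2M_j^2\Bigr)\sum\psi_k^2+\frac12\sum(\psi_{k+1}-\psi_k)^2 .
\]
Hence $\lm\le2-\delta$ provided that $N^{2/3}M_j^2\le c(\sqrt x+(j-2x)_+)$ for every $j$. The variables $N^{1/3}M_j$ are uniformly sub-Gaussian. So $\Prob'(\lm\le2-\delta)\ge1-1/x$ for large $L$. The lower bound follows from the entropy inequality $\log\Prob(\Omega)\ge-(\mathrm{Ent}(\Prob'|\Prob)+\log2)/\Prob'(\Omega)$.
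\end{proof}

Let $\eta'=4\eta\log(1/\delta)$. By \eqref{e-f}, $f\le\delta^4$ below $w-\eta'$. This gives the first inequality in
\begin{equation}\label{e-sandwich}
e^{-N^2\delta^4}\,\Prob(\lm\le w-\eta')\le Z_H\le2\,\Prob(\lm\le w+2\eta).
\end{equation}
Applied to $H_G$, together with Lemma \ref{lem-gauss}, it shows that $Z_{H_G}\ge e^{-Cx^3}$. By Proposition \ref{prop-main}(a) the same holds for $Z_H$. Part (b) therefore applies to both ensembles, and it gives the second inequality in \eqref{e-sandwich}.

Now use \eqref{e-sandwich} for $H$ and for $H_G$, together with Proposition \ref{prop-main}(a) and Lemma \ref{lem-gauss}. The choice $w=2-\delta+\eta'$ gives the upper bound of Theorem \ref{thm1}, and $w=2-\delta-2\eta$ gives the lower bound. The relative error is $O(x^{-1/2}+\eta'/\delta+\delta^{0.03})$. \qed

\section{The law of an entry}\label{sec-entry}

The parameters \eqref{e-par} are no longer in use. In this section $H$ has zero diagonal, and $\xi_1,\dots,\xi_n$, with $n=\beta N(N-1)/2$, are its real variables.

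We use two standard facts. Marginals of log-concave functions are log-concave \cite{Pr}. A uniformly log-concave measure satisfies the Poincar\'e inequality and Gaussian concentration, with constants independent of the dimension, and so do its conditionings on any set of coordinates \cite{BL,AGZ}.

Fix an even function $W:\R\to\R$ with $0<c\le W''\le C$. For $k\ge1$ and $y>0$ let
\begin{equation}\label{e-V}
V(\lambda)=V_k(\lambda)=k^{-1}\log\bigl(1+e^{k^2(\lambda-y)}\bigr).
\end{equation}
This function is convex and analytic in a strip, and $V''$ is a Schwartz function. Let $\nu$ have density proportional to $\exp(-\sum W(\xi_j)-N\tr V(H))$. This measure is uniformly log-concave. It is invariant under conjugation by signed permutation matrices, where for $\beta=2$ the signs include $\pm\mathrm i$. So the $\xi_j$ have a common symmetric law.

\begin{prop}\label{prop-entry}
As $N\to\infty$, every subsequential limit of the law of $\xi_1$ under $\nu$ has density proportional to $e^{-W(\xi)-r\xi^2}$ for some $r\ge0$.
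\end{prop}

The proof uses the following variant of the central limit theorem of \cite{JLV}.

\begin{lem}\label{lem-clt}
Let $X,X'$ be independent, centered, uniformly log-concave vectors of dimension at most $2N$, and let $\|A\|\le C$. Then every subsequential limit in law of $Y=X^TAX'/\sqrt N$ is a centered Gaussian.
\end{lem}

\begin{proof}
The Poincar\'e inequality bounds $\E X_i\varphi(X)$ by $C\|\nabla\varphi\|_{L^2}$. As in \cite{CFP}, the Riesz theorem gives a matrix $T=T(X)$ with $\E X_i\varphi=\E\sum_jT_{ij}\partial_j\varphi$ and $\E\|T\|_2^2\le CN$. Put $\psi=AX'/\sqrt N$ and $M=\E\psi\psi^T$, so that $\|M\|\le C/N$. For $\varphi:\R\to\R$ with two bounded derivatives,
\begin{align*}
\E Y\varphi(Y)&=\E\,(\psi^TT\psi)\,\varphi'(Y),\\
\E\,(X^TMX)\,\varphi'(Y)&=\E\tr(TM)\,\varphi'(Y)+\E\,(X^TMT\psi)\,\varphi''(Y).
\end{align*}
Given $X$, the form $\psi^TT\psi$ has mean $\tr TM$ and variance at most $C\|T\|_2^2/N^2$. The form $X^TMX$ has mean $\E Y^2$ and variance $O(1/N)$. Finally, $\E|X^TMT\psi|\le CN^{-3/2}\E\|T\|_2|X|=O(N^{-1/2})$. Hence $\E Y\varphi(Y)=\E Y^2\,\E\varphi'(Y)+O(N^{-1/2})$, and Stein's characterization applies.
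\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-entry}]
Let $B$ now be the minor without the indices $1$ and $2$, with resolvent $R$. Let $u_1,u_2$ be $\sqrt N$ times the two columns that border $B$. Let $x=\sqrt Nh_{12}$, and take $\xi_1=\xi_{12}$. Since $\nu$ is centered, Gaussian concentration and a net argument give $\nu(\|B\|\le C)\to1$.

\medskip\noindent\emph{Step 1: the conditional law.}
Fix a sequence of minors with $\|B\|\le C$. Let $B_j$ be $B$ bordered by the column $u_j/\sqrt N$ alone. Define a law $\nu'$ for $(u_1,u_2,x)$ by replacing $\tr V(H)$ with $\tr V(B_1)+\tr V(B_2)$ in the density of $\nu(\cdot\,|B)$. Under $\nu'$ the three variables are independent, centered and uniformly log-concave. Also, $\nu(\cdot\,|B)$ is proportional to $e^{-\Xi}\nu'$, where
\[
\Xi=N\bigl[\tr V(H)-\tr V(B_1)-\tr V(B_2)+\tr V(B)\bigr].
\]
Under both laws, with probability tending to one, all four spectra lie in a fixed interval. Let $\mathcal C$ be a fixed contour around this interval, inside the strip where $V$ is analytic. Put $\zeta(z)=u_1^*R(z)u_2/\sqrt N$ and $S_j=z-u_j^*Ru_j/N$, and write $\varphi^\sharp(z)=\overline{\varphi(\bar z)}$. Schur's formula gives
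\begin{equation}\label{e-cross}
\frac{\det(z-H)\det(z-B)}{\det(z-B_1)\det(z-B_2)}=1-\frac{(x+\zeta)(x+\zeta)^\sharp}{NS_1S_2}.
\end{equation}
Here $1/S_j$ is a resolvent entry of $B_j$, so it is bounded near $\mathcal C$. Under both laws, $x$ and $\zeta(z)$ are centered by symmetry. They have bounded variance by the Poincar\'e inequality, uniformly for $z$ near $\mathcal C$. By Cauchy's estimates, $\zeta$ is tight as an analytic function there. Taking logarithms in \eqref{e-cross} gives, in probability,
\[
\Xi=\frac1{2\pi\mathrm i}\oint_{\mathcal C}V'\,\frac{(x+\zeta)(x+\zeta)^\sharp}{S_1S_2}\,dz+o(1).
\]
In particular $\Xi$ is tight under both laws.

Under $\nu'$, $S_j(z)$ has variance $O(1/N)$. Along a subsequence, $S_1$ and $S_2$ converge to a deterministic function. By Lemma \ref{lem-clt}, $\zeta$ converges along a further subsequence to a centered Gaussian function $\zeta_\infty$, independent of $x$. So $(x,\Xi)$ converges in law to $(x,Q(x+\zeta_\infty))$, where $Q$ is a continuous real quadratic form.

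Tightness of $\Xi$ under both laws keeps $\int e^{-\Xi}d\nu'$ bounded away from $0$ and $\infty$. Testing against compactly supported functions of $(x,\Xi)$, we find that the limit law of $x$ under $\nu(\cdot\,|B)$ is its law under $\nu'$, tilted by $\E e^{-Q(x+\zeta_\infty)}$. In particular this Gaussian integral is finite. It is therefore a constant times the exponential of a quadratic form in $x$. For $\beta=2$ that form is invariant under $x\mapsto\mathrm ix$, so it is a multiple of $|x|^2$.

Thus the limit law of $\xi_1$ given $B$ is proportional to $e^{-W-r\xi^2}$. For finite $N$, the conditional density of $\xi_1$ is $e^{-W}$ times an even log-concave function. Such a factor cannot increase the second moment. Hence $r\ge0$.

\medskip\noindent\emph{Step 2: independence of the minor.}
The number $r$ is determined by the second moment. So it remains to show that $m(B)=\E[\xi_1^2\,|\,B]$ has variance $o(1)$. Let $M$ be a Hermitian direction supported on the minor, with $\|M\|_2=1$. The derivative of $m$ along $M/\sqrt N$ is $-\Cov(\xi_1^2,\sqrt N\tr MV'(H)\,|\,B)$. Write $V''(\lambda)=\int e^{\mathrm is\lambda}\phi(s)\,ds$. The conditional Poincar\'e inequality bounds the square of this covariance by $C\,\E[|Te_1|^2+|Te_2|^2\,|\,B]$, where
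\[
T=\int\phi(s)\int_0^1e^{\mathrm is(1-\theta)H}Me^{\mathrm is\theta H}\,d\theta\,ds
\]
is the gradient of $H\mapsto\tr MV'(H)$. Duhamel's formula gives
\[
|Me^{\mathrm isH}e_j|\le\frac1{\sqrt N}\int_{-|s|}^{|s|}\bigl(|Me^{\mathrm is'B}u_1|+|Me^{\mathrm is'B}u_2|\bigr)\,ds',\qquad j=1,2 .
\]
Given $B$, the vectors $u_j$ are centered with bounded covariance. So the right side has conditional $L^2$ norm at most $C|s|/\sqrt N$. Thus $m$ is $CN^{-1/2}$-Lipschitz in the variables $\xi_j$, and $\Var m=O(1/N)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec-pf2}

Until the last paragraph, $H$ has zero diagonal, $y>0$, and $p_N(y)=\Prob(\lm\le y)$. We allow $\xi$ to have any positive variance.

\subsection{Soft and hard walls}

For a deterministic Hermitian matrix $Y$, the function $Y\mapsto\Prob(\lm(H+Y)\le y)$ is log-concave. It is also invariant under conjugation by signed permutation matrices. Averaging over this group gives
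\begin{equation}\label{e-sym}
\Prob(\lm(H+Y)\le y)\le p_N(y-N^{-1}\tr Y).
\end{equation}
In the same way, $\E e^{-N\tr V(H+Y)}$ does not decrease when $Y$ is replaced by the scalar $N^{-1}\tr Y$.

\begin{lem}\label{lem-wall}
With $V_k$ as in \eqref{e-V},
\[
\lim_{k\to\infty}\limsup_{N\to\infty}N^{-2}\bigl|\log\E e^{-N\tr V_k(H)}-\log p_N(y)\bigr|=0 .
\]
\end{lem}

\begin{proof}
Put $\epsilon=k^{-1/3}$. From the definition of $V_k$,
\[
e^{-N^2/k}p_N(y)\le\E e^{-N\tr V_k(H)}\le e^{-N^2/\epsilon}+\Prob\bigl(\tr(H-y)_+\le\epsilon^2N\bigr).
\]
A matrix $Y\ge0$ with $\tr Y\le\epsilon^2N$ has at most $2^{-j}\epsilon N$ eigenvalues in $(2^j\epsilon,2^{j+1}\epsilon]$. The corresponding part of $Y$ can be approximated in norm to within $2^{-j}\epsilon$, by a net of size $\exp(C(j+1)2^{-j}\epsilon N^2)$. Summing over $j\ge0$, we cover all such $Y$ by $e^{C\epsilon N^2}$ balls of radius $3\epsilon$. By \eqref{e-sym}, the last probability is at most $e^{C\epsilon N^2}p_N(y+7\epsilon)$.

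The functions $N^{-2}\log p_N$ are concave. The density of $H$ decreases along rays and $\Prob(\|H\|\le C)\ge\frac12$, so $p_N(y)\ge\frac12\min(1,y/C)^n$. Hence these functions are locally Lipschitz on $(0,\infty)$, uniformly in $N$. The lemma follows.
\end{proof}

\subsection{Gaussian entries}

Let $\Sigma(\mu)=\iint\log|\lambda-\lambda'|\,d\mu\,d\mu$. We claim that
\begin{equation}\label{e-Sigma}
\max\Bigl\{\Sigma(\mu):\ \mu((-\infty,y])=1,\ \int\lambda\,d\mu=0,\ \int\lambda^2d\mu\le s\Bigr\}=\tfrac12\log s-\tfrac14-J(y/\sqrt s).
\end{equation}
By scaling we may take $s=1$. For $1\le y\le2$, take $\gamma$ as in \eqref{e-J} and put $\ell=y/(1-\gamma)$. Let $\mu$ be the law of $\lambda=y-\ell(1-\cos\theta)$, where $\theta\in[0,\pi]$ has density
\[
\pi^{-1}\bigl(1+2\gamma\cos\theta+(2\gamma-1)\cos2\theta\bigr).
\]
This measure has mean $0$ and variance $1$. On its support, its logarithmic potential is $\log(\ell/2)-2\gamma\cos\theta-(\gamma-\frac12)\cos2\theta$, a convex polynomial in $\lambda$ of degree at most two. The density of $\mu$ vanishes at the left endpoint. To the left of that point the potential is concave and tangent to the polynomial, so it lies below it. As $\Sigma$ is concave, $\mu$ is the maximizer. Its value is $\log(\ell/2)-2\gamma^2-(\gamma-\frac12)^2=-\frac14-J(y)$. For $y<1$, the same argument applies with $\gamma=\frac12$ and $\ell=2y$, since the polynomial is then linear. For $y>2$ the maximizer is the semicircle law. This proves \eqref{e-Sigma}, and shows that its right side is concave in $s$.

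By \cite{BG} and \cite[Theorem 2.6.1]{AGZ}, the spectral measure of $H_G$ satisfies a large deviation principle at speed $N^2$, with good rate function $\frac\beta2(\frac12\int\lambda^2d\mu-\Sigma(\mu)-\frac34)$. The second moment is exponentially tight, so the principle holds in the Wasserstein-$1$ topology.

Write $H_G=H+D$ with $D$ diagonal. Use the symmetrization after \eqref{e-sym} for the upper bound, and the event $\|D\|\le\epsilon$ for the lower bound. For large $N$ this gives
\[
\tfrac12e^{-k\epsilon N^2}\le\frac{\E[e^{-N\tr V_k(H_G)};\ |\tr H_G|\le\epsilon N]}{\E e^{-N\tr V_k(H)}}\le e^{k\epsilon N^2}.
\]
Apply Varadhan's lemma, and let $\epsilon\to0$ and then $k\to\infty$. By Lemma \ref{lem-wall} and \eqref{e-Sigma}, we obtain for standard Gaussian $\xi$
\begin{equation}\label{e-gaussld}
\lim_{N\to\infty}n^{-1}\log p_N(y)=-\min_{s>0}\bigl\{\tfrac12(s-1-\log s)+J(y/\sqrt s)\bigr\}.
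\end{equation}

\subsection{The interpolation}

Suppose first that $\xi$ has a smooth even density $e^{-U}$ with $0\le U''\le C$. For $0\le t\le1$ and $a,s>0$, set
\begin{align*}
F_N(t,a)&=\frac1n\log\int_{\{\lm\le y\}}\prod_{j=1}^ne^{-tU(\xi_j)-a\xi_j^2}\,d\xi_j,\\
\mathcal S(t,s)&=\inf_{r\ge0}\Bigl\{rs+\log\int e^{-tU(\xi)-r\xi^2}d\xi\Bigr\}.
\end{align*}
The minimizer is $r(t,s)=\partial_s\mathcal S$. Where it is positive, $\mathcal S$ is smooth, and the law proportional to $e^{-tU-r\xi^2}$ has $\E\xi^2=s$ and $\E U=-\partial_t\mathcal S$. The function $r(t,s)$ is nonincreasing in $t$, because $U$ is nondecreasing in $|\xi|$.

Define $F_{N,k}$ by replacing the constraint $\lm\le y$ with the weight $e^{-N\tr V_k(H)}$. By the Poincar\'e inequality, its second derivatives in $(t,a)$ are locally bounded, uniformly in $N$ and $k$. Pass to a subsequence along which $F_{N,k}$ converges for every integer $k$. By Proposition \ref{prop-entry} with $W=tU+a\xi^2$, each limit satisfies
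\begin{equation}\label{e-HJ}
\partial_tF=(\partial_t\mathcal S)(t,-\partial_aF),\qquad r(t,-\partial_aF)\ge a .
\end{equation}
By Lemma \ref{lem-wall}, these limits converge as $k\to\infty$ to $F=\lim F_N$. Their gradients converge too. The function $F$ is convex and tends to $-\infty$ as $a\to\infty$, so $\partial_aF<0$. Hence $F$ is a $C^{1,1}$ solution of \eqref{e-HJ}. Put $j(s)=J(y/\sqrt s)$. By \eqref{e-gaussld} and scaling,
\begin{equation}\label{e-init}
F(0,a)=\max_{s>0}\{\mathcal S(0,s)-j(s)-as\},\qquad\mathcal S(0,s)=\tfrac12\log(2\pi es).
\end{equation}

Differentiate \eqref{e-HJ} in $a$. The locally Lipschitz function $s=-\partial_aF$ satisfies $\partial_ts+(\partial_tr)(t,s)\,\partial_as=0$. So $s$ is constant along the characteristics, and $a-r(t,s)$ is constant along them as well.

Fix $a>0$, and let $s_*$ maximize $\mathcal S(1,s)-j(s)-as$. Put $a(t)=r(t,s_*)-j'(s_*)$. Then $a(t)\ge a(1)=a$. The function in \eqref{e-init} is concave by \eqref{e-Sigma}, so $s_*$ maximizes it at $a(0)$. Thus $-\partial_aF(0,a(0))=s_*$, and $a(t)$ is a characteristic. By \eqref{e-HJ}, the quantity $F(t,a(t))+a(t)s_*-\mathcal S(t,s_*)$ is constant. At $t=0$ it equals $-j(s_*)$. Therefore
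\[
F(1,a)=\max_{s>0}\{-\Lambda^*(s)-j(s)-as\},
\]
whatever the subsequence.

Conditionally on $\lm\le y$, the density of $\xi_1$ is $e^{-U}$ times an even log-concave function. So its second moment is at most $\E\xi^2$. Jensen's inequality gives $0\le n^{-1}\log p_N(y)-F_N(1,a)\le a\,\E\xi^2$. Letting $a\to0$, we conclude that
\begin{equation}\label{e-zero}
\lim_{N\to\infty}N^{-2}\log p_N(y)=-I_0(y),\qquad I_0(y)=\frac\beta2\inf_{s>0}\bigl\{\Lambda^*(s)+J(y/\sqrt s)\bigr\}.
\end{equation}
The infimum may be restricted to $s\le\E\xi^2$, since $\Lambda^*$ vanishes beyond that point.

\subsection{General entries}

Let $\xi$ be as in Theorem \ref{thm2}. Add to it an independent centered Gaussian variable of variance $\epsilon^2$, and mark the resulting quantities with $\epsilon$. The new density is smooth and $0\le U_\epsilon''\le\epsilon^{-2}$, so \eqref{e-zero} applies to it. The added matrix has trace zero, and its norm is at most $3\epsilon$ with probability at least $\frac12$. By \eqref{e-sym},
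\[
p_N^\epsilon(y)\le p_N(y)\le2p_N^\epsilon(y+3\epsilon).
\]
As $\epsilon\to0$, $\Lambda^*_\epsilon\to\Lambda^*$ locally uniformly on $(0,\infty)$. The densities are uniformly bounded, so $\Lambda^*_\epsilon(s)\ge-\frac12\log s-C$. Hence \eqref{e-zero} holds for $\xi$. It also holds for $y\le0$, where $p_N=0$ and $I_0=\infty$.

Finally, restore the diagonal, and put $m_N=-N^{-3/2}\sum d_i$. By \eqref{e-sym}, for every $m\in\R$,
\[
\Prob(d\le-m\sqrt N)^N\,p_N(y+m)\le\Prob(\lm\le y)\le\E\,p_N(y+m_N).
\]
The hypothesis on $d$ gives $\limsup_{\theta\to\infty}\theta^{-2}\log\E e^{-\theta d}\le v/2$. So for $m>0$, Chernoff's bound gives
\[
\limsup_{N\to\infty}N^{-2}\log\Prob(m_N\ge m)\le-\frac{m^2}{2v}.
\]
The factor $\Prob(d\le-m\sqrt N)^N$ has exactly this rate for $m>0$, and rate zero for $m<0$. The functions $p_N$ are increasing, and $I_0:\R\to[0,\infty]$ is continuous. Thus the two bounds match, and the limit is $-\inf_{m\ge0}\{I_0(y+m)+m^2/(2v)\}$. This proves Theorem \ref{thm2}. \qed

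\end{document}
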